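\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{framed}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CSP}{\operatorname{CSP}}
\newcommand{\ECSP}{\operatorname{EdgeCSP}}
\newcommand{\Test}{\textsc{Test}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\Ff}{\mathcal{F}}

\title{The Power of Refinement and Parity for Edge CSPs:\\ All $\Delta$-Matroids Are Tractable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An edge CSP is a constraint satisfaction problem in which every variable occurs in two constraints. Perfect matching is the best-known example. Feder showed in 2001 that, for Boolean languages with constants, this restriction can make an NP-hard problem easier only if every relation is a $\Delta$-matroid. It has been conjectured that all such languages are tractable. This was known for even $\Delta$-matroids and, more generally, for coverable ones.

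\smallskip
We prove the conjecture. We give a deterministic algorithm that solves any Boolean edge CSP with $n$ variables and $\Delta$-matroid constraints of arity at most $d$ in time $2^{O(d)}n^{O(1)}$. This completes the P versus NP-complete dichotomy for Boolean edge CSPs over finite languages with constants. The algorithm resembles the BLP+Affine algorithm for promise CSPs: it first discards local assignments by a counting argument, and then applies a parity argument to those that remain.
\end{abstract}

\section{Introduction}

Schaefer's theorem~\cite{Sch78} explains which sets $\Gamma$ of Boolean relations give a tractable constraint satisfaction problem $\CSP(\Gamma)$. It does not explain why perfect matching is tractable. Matching uses the ``exactly one'' relations, which are NP-hard in general, but it uses each variable only twice. The restriction of $\CSP(\Gamma)$ to such instances is denoted $\ECSP(\Gamma)$, since the variables are the edges of a graph whose vertices are the constraints.

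Feder~\cite{Fed01} proved the following hardness theorem. If $\Gamma$ contains the constants $\{0\}$ and $\{1\}$, if $\CSP(\Gamma)$ is NP-hard, and if some relation of $\Gamma$ is not a \emph{$\Delta$-matroid}, then $\ECSP(\Gamma)$ is NP-hard. Algorithms have been found for many classes of $\Delta$-matroids: symmetric~\cite{Cor88}, compact~\cite{Ist97}, co-independent~\cite{Fed01}, local~\cite{DF03}, linear and binary~\cite{GIM03,DF03}, and others~\cite{FF06,DK15}. The conjecture that \emph{all} $\Delta$-matroids are tractable has remained open; see~\cite{SZ23} for a recent statement.

Our main result (Theorem~\ref{thm:main}) proves this conjecture for every finite language. With the theorems of Schaefer and Feder, it gives a dichotomy for Boolean edge CSPs with constants (Corollary~\ref{cor:dich}).

Our algorithm resembles the BLP+Affine algorithm of Brakensiek, Guruswami, Wrochna and \v{Z}ivn\'y~\cite{BGWZ20}. Their key idea is to apply the affine relaxation to a \emph{refinement} of the instance, obtained by discarding the local assignments that a linear program rules out. Congruences that fail for the original constraints may hold for the refined ones. Our problem is similar, because the tuples of a general $\Delta$-matroid have both parities, so the parity obstruction of matching theory can appear only after a refinement. We reduce to instances in which a single parity equation decides the answer once the tuples of the wrong parity have been discarded.

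We do not solve a linear program to discard these tuples. Its place is taken by a Hall-type count, in which the constraints can serve one fewer group of variables than is needed. This count does not prove unsatisfiability. It proves only that every solution could be turned into a near-solution by changing a known set of variables (Theorem~\ref{thm:soft}). The new observation is that this suffices, provided that we look for a lexicographically least solution.

The closest earlier work is that of Kazda, Kolmogorov and Rol\'inek~\cite{KKR18}. They extend Edmonds' blossom algorithm~\cite{Edm65} to \emph{even} $\Delta$-matroids, whose tuples all have the same parity. By a reduction they also handle \emph{coverable} $\Delta$-matroids, which include the classes above. Example~\ref{ex:noncover} shows that coverability can fail already in arity four. Their algorithm remains polynomial for even relations of unbounded arity given as lists, whereas ours is exponential in the arity. Some restriction on the input is necessary, since matroid parity needs exponentially many queries in the oracle model~\cite{JK82}.

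Several of our tools have classical ancestors. Labelings and augmenting walks are as in~\cite{KKR18}, and our blocks play the role of blossoms, although we never contract them. Keeping one near-solution per variable follows the matching algorithm of Lov\'asz and Plummer~\cite[Chapter~9]{LP86}, and Lemma~\ref{lem:connect} is a relative of Gallai's lemma. Guessing the vertices that change parity goes back to work on general factors~\cite{Cor88,DP18}. Tracking a lexicographically extreme witness is reminiscent of the left-set method~\cite{OW91}. The proof of Theorem~\ref{thm:main} is self-contained.

\section{Notation}

\subsection{$\Delta$-Matroids and Edge CSPs}

We write $\alpha\oplus a$ for the Boolean tuple $\alpha$ with coordinate $a$ flipped, and call these two tuples \emph{adjacent}. A nonempty Boolean relation $M$ is a \emph{$\Delta$-matroid} if, whenever $\alpha,\beta\in M$ differ at $a$, either $\alpha\oplus a\in M$, or $\alpha\oplus a\oplus b\in M$ for some other coordinate $b$ at which they differ. We call this \emph{exchanging from $\alpha$ towards $\beta$ at $a$}.

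The projection of $M$ to the coordinates in $A$ is $M|A$. A \emph{face} of $M$ is a nonempty set obtained by fixing the values of some coordinates. The \emph{section} $M[A;\alpha]$ consists of the restrictions to $A$ of the tuples of $M$ that agree with $\alpha$ outside $A$. Projections, faces and nonempty sections of $\Delta$-matroids are $\Delta$-matroids, and so is the result of complementing a coordinate.

An \emph{instance} $I$ is a loopless multigraph with a $\Delta$-matroid $M_v$ at each vertex $v$, whose coordinates are the edges at $v$. It has $n$ edges and maximum degree at most $d$. (A variable that occurs once can be given a second, trivial constraint, and a loop can be subdivided by an equality constraint.) \emph{Efficiently} means in time $2^{O(d)}n^{O(1)}$.

A \emph{labeling} $f$ chooses a tuple $f_v\in M_v$ at each vertex. An edge is a \emph{defect} of $f$ if its two ends give it different values. A \emph{solution} has no defects, a \emph{near-solution} has exactly one, and an \emph{optimal} labeling has as few as possible. For an edge set $A$, the \emph{projection} $I|A$ and the \emph{section} $I[A;f]$ are the instances on $A$ with relations $M_v|A$ and $M_v[A;f_v]$ respectively. Any labeling of $I[A;f]$ can be substituted for the part $f|A$ of $f$. An instance is \emph{critical} if we are given, for each edge, a near-solution having that edge as its defect.

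\subsection{Moves and Walks}

Let $e$ be a defect of $f$ and $v$ an end of $e$. If $f_v\oplus e\in M_v$, then passing to this tuple is a \emph{closing step}. Otherwise, passing to a tuple $f_v\oplus e\oplus e'\in M_v$ with $e'\ne e$ is a \emph{non-closing step}. If $e'$ was not a defect, we call this step a \emph{move} of the defect from $e$ to $e'$. All other steps reduce the number of defects. Moves are reversible, and they preserve the parity of every $f_v$.

Suppose that $e$ is not a defect of another labeling $g$. By the exchange axiom, some step at an end of $e$ flips only values on which $f$ and $g$ differ. We can repeat this with the moved defect until the number of defects drops or the moved defect lands on a defect of $g$. This is a \emph{walk towards $g$}. If $g$ has fewer defects than $f$, then repeated walks reduce the number of defects of $f$.

\begin{lemma}\label{lem:section}
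Let $M$ be a $\Delta$-matroid containing $\alpha$ and $\alpha\oplus a\oplus b$, where $a\ne b$ lie outside $A$. If $M$ contains neither $\alpha\oplus a$ nor any $\alpha\oplus a\oplus c$ with $c\in A$, then $M[A;\alpha]=M[A;\alpha\oplus a\oplus b]$.

Consequently, a non-closing step of $f|B$ in a projection $I|B$ is also a step of $f$ in $I$, and it preserves the section on the complement of $B$.
\end{lemma}

\begin{proof}
The section $M[A;\alpha\oplus a]$ is empty, since otherwise we could exchange from $\alpha$ towards it at $a$. So if we exchange at $a$ from a tuple of the first section towards $\alpha\oplus a\oplus b$, we must also flip $b$. This gives one inclusion, and exchanging back at $b$ gives the other. For the consequence, let the step flip $e,e'$ at $v$. No tuple of $M_v$ agrees with $f_v\oplus e$ on $B$. Exchange at $e$ therefore gives $f_v\oplus e\oplus e'\in M_v$, and the first part applies.
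\end{proof}

\begin{lemma}\label{lem:grow}
Suppose we are given a labeling $f$ of $I$, and a labeling of $I|A$ with fewer defects than $f|A$. Then we can efficiently find a labeling of $I$ that has fewer defects in $A$ than $f$ has, and whose set of defects outside $A$ differs from that of $f$ in at most one edge.
\end{lemma}

\begin{proof}
Walk in $I|A$ until the number of defects drops. Non-closing steps lift to $I$ by Lemma~\ref{lem:section}. By the exchange axiom, a closing step lifts with at most one further flip, which lies outside $A$.
\end{proof}

\begin{lemma}\label{lem:connect}
Suppose that for every edge $e$ we are given a labeling with $k$ defects, one of which is $e$. Given two labelings with $k$ defects, we can efficiently find either a sequence of moves from one to the other, or a labeling with fewer than $k$ defects.
\end{lemma}

The proof is in Appendix~\ref{app:connect}. We will also use the following consequence.

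\begin{corollary}\label{cor:support}
Let $X$ be an edge set, and let $j$ be the least number of defects that a labeling can have outside $X$. Let $A$ be the set of edges outside $X$ that are defects of labelings attaining this minimum. Then every labeling has at least $j$ defects in $A$, and all labelings with exactly $j$ defects in $A$ have the same section on the complement of $A$.
\end{corollary}

\begin{proof}
Suppose that some labeling had fewer than $j$ defects in $A$. Then Lemma~\ref{lem:grow}, applied in the projection that omits $X$, would contradict the choice of $j$ or of $A$. Hence, by Lemma~\ref{lem:connect}, the labelings of $I|A$ with $j$ defects are joined by moves. Now apply Lemma~\ref{lem:section}.
\end{proof}

We call $A$ the \emph{support outside $X$}.

\section{Refine+Parity Algorithm and Analysis}\label{sec:alg}

\begin{theorem}\label{thm:main}
There is a deterministic algorithm which, given an edge CSP instance with $n$ variables and $\Delta$-matroid constraints of arity at most $d$, finds a solution or correctly reports that none exists, in time $2^{O(d)}n^{O(1)}$.
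\end{theorem}

The refinement rests on the following notion.

\begin{definition}
A nonempty edge set $U$ is \emph{soft} if, for every solution $g$ and every $z\in U$, some near-solution with defect $z$ agrees with $g$ outside $U$.
\end{definition}

\begin{theorem}\label{thm:soft}
Given an instance $J$ and a labeling with at least one defect, we can efficiently find either a labeling with fewer defects or a soft set.
\end{theorem}

We prove Theorem~\ref{thm:soft} in Sections~\ref{sec:blocks} and~\ref{sec:stall}. Here we deduce Theorem~\ref{thm:main} from it.

Fix an order on the edges. In a labeling, give each edge the average of the values at its two ends, so that a defect has value $1/2$, and order labelings lexicographically. The procedure $\Test(J)$ starts from any labeling and applies Theorem~\ref{thm:soft} repeatedly. If it reaches a solution, it returns it. If it obtains a soft set, it fixes the first edge of that set to $0$ at both ends, deletes the edge, and starts again. It fails if a relation becomes empty.

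\begin{lemma}\label{lem:test}
$\Test$ runs efficiently. If the least labeling of $J$ with at most one defect is a solution $g$, then $\Test(J)$ returns a solution.
\end{lemma}

\begin{proof}
Theorem~\ref{thm:soft} is applied $O(n^2)$ times. We show by induction that $g$ is $0$ on every edge that gets fixed, so that no relation becomes empty. Let $U$ be a soft set of the current instance and $z$ its first edge. By induction $g$ solves the current instance, so some near-solution with defect $z$ agrees with $g$ outside $U$. If $g$ were $1$ on $z$, this near-solution would be less than $g$.
\end{proof}

Let $I$ be critical, and let $f$ be a near-solution with defect $s$. For an end $u$ of $s$, we define an instance $I^u$. Detach $s$ from its other end, where we fix its value as in $f$. Attach it instead to a new vertex $t$ with relation $\{0,1\}$. Now $f$ extends to a solution of $I^u$, and by complementing edges we arrange that this solution is all zero. A tuple of $I^u$ is \emph{odd} if it has an odd number of ones. The algorithm for critical instances is shown in Figure~\ref{fig:alg}.

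\begin{figure}[h]
\begin{framed}
\begin{enumerate}
\item For each end $u$ of $s$, each pair of distinct vertices $v,w$ of $I^u$, and all odd tuples $\beta\in M_v$ and $\gamma\in M_w$, run $\Test$ on $I^u$ with $M_v$ and $M_w$ replaced by $\{\beta\}$ and $\{\gamma\}$.
\item If some run returns a solution, \textbf{Accept}.
\item Otherwise, refine both instances $I^u$ by discarding all odd tuples at the original vertices. Summing over these vertices modulo $2$ now rules out $s=1$. \textbf{Reject}.
\end{enumerate}
\end{framed}
\caption{Refine+Parity algorithm for a critical instance}
\label{fig:alg}
\end{figure}

\begin{lemma}\label{lem:critical}
The Refine+Parity algorithm accepts a critical instance $I$ if and only if $I$ has a solution. In that case we can efficiently find one.
\end{lemma}

\begin{proof}
Suppose that a run returns a solution of $I^u$. If it has $s=1$, it is a solution of $I$. If it has $s=0$, it is a near-solution of $I$ whose parity differs from that of $f$ at some vertex. No sequence of moves joins it to $f$, so Lemma~\ref{lem:connect} gives a solution of $I$.

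Conversely, a solution of $I$ differs from $f$ on $s$ at exactly one end $u$. It gives a solution of $I^u$ whose tuple at $t$ is odd. Let $g$ be the least solution of $I^u$ that has an odd tuple. The number of odd tuples of a solution is even, so $g$ has odd tuples at two vertices $v$ and $w$. Let $J$ be $I^u$ with these two tuples prescribed.

No solution of $J$ is less than $g$. Suppose that a near-solution of $J$ is less than $g$, and walk it in $I^u$ towards the all-zero solution. The walk only turns ones into zeros, and it consists of moves followed by one closing step. It therefore changes the parity at just one vertex. The result is a solution that is less than $g$ and is still odd at $v$ or $w$, a contradiction. By Lemma~\ref{lem:test}, $\Test(J)$ returns a solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We solve the projections to the first $i$ edges for $i=0,1,\dots,n$. A solution of one projection extends to a labeling of the next with at most one defect. So it suffices to solve an instance $I$ given a near-solution $f$.

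We maintain an edge set $U$, initially consisting of the defect of $f$, such that each edge of $U$ is the defect of a known near-solution of $I$. Then $I|U$ is critical, and we apply Lemma~\ref{lem:critical} to it. If $I|U$ has no solution, neither does $I$. Otherwise Lemma~\ref{lem:grow} gives either a solution of $I$ or a near-solution whose defect lies outside $U$. In the latter case we add this edge to $U$ and repeat.
\end{proof}

\begin{corollary}\label{cor:dich}
Let $\Gamma$ be a finite set of nonempty Boolean relations containing $\{0\}$ and $\{1\}$. If $\Gamma$ is Horn, dual Horn, bijunctive or affine, or consists of $\Delta$-matroids, then $\ECSP(\Gamma)$ is in P. Otherwise it is NP-complete.
\end{corollary}

\begin{proof}
By Schaefer's theorem, $\CSP(\Gamma)$ is in P in the first four cases and is NP-complete otherwise. Now apply Theorem~\ref{thm:main} and Feder's theorem, as stated in the introduction.
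\end{proof}

\section{Extension of Blossoms to Arbitrary $\Delta$-Matroids}\label{sec:blocks}

In this section and the next, $J$ is an instance with relations $M_v$, and $I=J|U$ is a critical projection of it. \emph{Every procedure stops as soon as it finds a solution of $I$.} We leave this outcome out of the statements.

\subsection{Regions and Blocks}

A \emph{region} consists of a set $X\subseteq U$ and a near-solution $f^X$ of $I$ with its defect in $X$, such that the section $C=I[X;f^X]$ is critical. Note that a solution of $C$ gives a solution of $I$. Let $v$ be a vertex meeting $X$, and let $C_v$ be its relation in $C$. A \emph{hole} at $v$ is a tuple $\eta$ such that $C$ becomes solvable when $C_v$ is replaced by $\{\eta\}$. For example, if the defect $e$ of a near-solution $w$ of $C$ is incident with $v$, then $w_v\oplus e$ is a hole. We call it the hole of $w$ at $v$.

We store a set $N_v$ of holes at each $v$, with a witnessing solution for each hole. Let $K_v$ be the set of tuples of $C_v$ adjacent to a member of $N_v$. A member of $N_v$ is \emph{near} if it is adjacent to a member of $K_v$. Each adjacent pair $(x,\eta)\in K_v\times N_v$ gives a \emph{stored near-solution} of $C$, obtained by putting $x$ at $v$ in the solution stored for $\eta$. We maintain three properties.
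\begin{enumerate}
\item[(R1)] $N_v$ is a $\Delta$-matroid disjoint from $C_v$.
\item[(R2)] Every stored near-solution has its tuple in $K_u$ at every vertex $u$ meeting $X$.
\item[(R3)] For every edge $e\in X$ at $v$, some $x\in K_v$ has $x\oplus e\in N_v$.
\end{enumerate}

To \emph{record} a near-solution $w$ of $C$, we do the following for each $v$. Walk $w$ towards a near-solution whose defect is incident with $v$, stop as soon as the defect is incident with $v$, and store the hole at $v$. Afterwards $w_v\in K_v$ for all $v$, and the holes of $w$ are stored. Recording one near-solution for each edge gives (R3). If (R2) fails, we record the offending near-solution.

Suppose that the exchange axiom fails in $N_v$ from $\eta$ towards $\eta'$ at $e$. Allow all tuples at $v$, flip $e$ at $v$ in the solution for $\eta$, and walk towards the solution for $\eta'$. This ends in a solution whose tuple at $v$ is $\eta\oplus e$ or $\eta\oplus e\oplus e'$, where $\eta$ and $\eta'$ differ at $e'$. We store this hole. (This is the usual proof that $\Delta$-matroids are closed under composition~\cite{BC95}.) If $N_v$ ever meets $C_v$, we have solved $C$. Each repair stores a new hole, and there are at most $2n\cdot 2^d$ holes. So (R1)--(R3) can be restored efficiently whenever we store something, and we always do so.

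A $\Delta$-matroid $S$ on the edges of $X$ at $v$ is \emph{faithful} if its tuples within distance one of $N_v$ are exactly the members of $K_v$. Thus $C_v$ is faithful.

\begin{lemma}\label{lem:faithful}
The adjacency graph between $K_v$ and the near holes is connected. A $\Delta$-matroid $S$ is faithful provided that it agrees with $C_v$ on all tuples within distance one of a near hole.
\end{lemma}

\begin{proof}
Consider the two-vertex instance with relations $S$ and $N_v$. The adjacent pairs in $K_v\times N_v$ are near-solutions of it, and every step from such a pair is a move to another such pair. Hence the instance has no solution, since we could walk towards it. By (R3) and Lemma~\ref{lem:connect}, all its near-solutions are joined by moves. This proves the second claim, and the case $S=C_v$ proves the first.
\end{proof}

\begin{definition}
A region $X$ is a \emph{block} if the following holds at every vertex $v$ meeting $X$. Whenever a section $M_v[X;\alpha]$ is faithful and $c\notin X$, the section $M_v[X;\alpha\oplus c]$ is empty or meets $K_v\cup N_v$.
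\end{definition}

A single edge is a block, since then $K_v\cup N_v=\{0,1\}$. Storing more holes preserves being a block, because fewer sections are faithful and $K_v\cup N_v$ grows. We write $C^X$, $K_v^X$ and $N_v^X$ when several regions are involved.

Let $P$ be a face of $M_v$ that fixes no edge of $X$. A \emph{slice} of $P$ is a nonempty relation obtained by fixing some further coordinates outside $X$ (possibly none) and projecting to $X$.

\begin{lemma}\label{lem:slices}
Suppose that $P|X$ is disjoint from $N_v$ and that some slice of $P$ is faithful. Then $P|X$ is faithful. If $X$ is a block, then every slice of $P$ is faithful.
\end{lemma}

\begin{proof}
For $x\in P|X$, let $Q(x)=\{\rho:(x,\rho)\in P\}$. By Lemma~\ref{lem:section}, two tuples of $P|X$ adjacent to the same member of $N_v$ have the same set $Q(x)$. By Lemma~\ref{lem:faithful}, this set is therefore one fixed set $Q$ for all $x\in P|X$ adjacent to a near hole. All these $x$ lie in the faithful slice, and hence in $K_v$. So $P|X$ is faithful, again by Lemma~\ref{lem:faithful}, and so is the section at each $\rho\in Q$.

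Now let $X$ be a block. Suppose that $(x',\rho')\in P$ with $\rho'\notin Q$. Take $\rho\in Q$ nearest to $\rho'$ and any $x\in K_v$. Exchange from $(x,\rho)$ towards $(x',\rho')$ at a coordinate $c\notin X$. If no edge of $X$ is flipped, we get a member of $Q$ nearer to $\rho'$. Otherwise the section at $\rho\oplus c$ is nonempty, so it meets $K_v$, and $\rho\oplus c\in Q$ is nearer to $\rho'$. This contradiction shows that all nonempty sections of $P$ on $X$ are faithful. Every slice is a union of such sections, so it is faithful too.
\end{proof}

In particular, for a block, fixing more coordinates in a faithful slice keeps it faithful as long as it stays nonempty.

We use a block $X$ in two kinds of instances, which we call its \emph{hosts}.
\begin{itemize}
\item The first kind contains all of $X$. Each vertex $v$ meeting $X$ carries a relation obtained from $M_v$ by fixing and projecting away coordinates outside $X$.
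\item The second kind contains only the edges of $X$ at one vertex $v$, which carries such a relation. Their other end is a single vertex with relation $N_v$.
\end{itemize}
A labeling of a host is \emph{faithful at $X$} if its sections on $X$ at these vertices $v$ are faithful. We may then substitute any stored near-solution for its part on $X$. In a host of the second kind, this means substituting an adjacent pair from $K_v\times N_v$.

The next lemma says that a block, like a blossom, absorbs a second defect.

\begin{lemma}\label{lem:absorb}
In a host of a block $X$, let $f$ be faithful at $X$ and have $j$ defects outside $X$. Given a labeling with fewer than $j$ defects outside $X$, we can efficiently find a labeling with at most $j$ defects in total.
\end{lemma}

\begin{proof}
Walk in the projection that omits $X$ until fewer than $j$ defects remain. By Lemma~\ref{lem:section}, the sections on $X$ do not change, except that a final closing step at a vertex $v$ may replace the faithful section $S$ by another nonempty section $S'$.

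If $S'$ avoids $N_v$, then it is faithful by Lemma~\ref{lem:slices}, applied to the face whose projection is $S\cup S'$. Whenever all sections are faithful, we fill $X$ with a stored near-solution. Otherwise $S'$ contains some $\eta\in N_v$. Exchanging back shows that $\eta$ is within distance one of $S$, so $\eta$ is near. By (R2), we can fill $X$ with the solution stored for $\eta$.
\end{proof}

\subsection{Merging Blocks}

Suppose that $U$ is partitioned into blocks. A \emph{conflict} is a pair of near-solutions $f,f'$ with their defects in the same block $X$, such that $f'|X$ cannot be substituted into $f$.

\begin{lemma}\label{lem:merge}
Given a conflict, we can efficiently turn a union of two or more blocks into a single block.
\end{lemma}

\begin{proof}
A \emph{candidate} consists of the following data:
\begin{itemize}
\item a section $C$ of a near-solution of $I$, taken on a union $B$ of blocks that contains its defect;
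\item a conflict $(f,f')$ in $C$;
\item for each block $X\subseteq B$, a near-solution $w^X$ of $C$ that is faithful at $X$ and whose part on $X$ is a stored near-solution.
\end{itemize}
We start with the candidate $C=I$. Because of the conflict, a candidate contains at least two blocks.

Let $\Ww$ consist of $f$, $f'$ and all results of substituting a stored near-solution of a block $X$ into $w^X$. These make $B$ a region, and we record all of them. If $B$ is a block, we are done. Otherwise there are a vertex $v$, a faithful section $S=M_v[B;\alpha]$, and a nonempty section $S'=M_v[B;\alpha\oplus c]$ disjoint from $K_v^B\cup N_v^B$. We will find either a new hole of $B$ or a smaller candidate. Repeating this proves the lemma.

Write $C(T)$ for $C$ with the relation at $v$ replaced by $T$. We use the following observation.
\begin{quote}
$(*)$ Let $T$ be faithful for $B$, and let $g$ be a labeling of $C(T)$ with at most one defect. Then we can find a new hole of $B$, unless $g_v\in K_v^B$ and the hole of $g$ at $v$, if it has one, lies in $N_v^B$.
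\end{quote}
Indeed, the members of $\Ww$ are near-solutions of $C(T)$. By Lemma~\ref{lem:connect} and a walk, we obtain a sequence of steps from $f$ to $g$ or to a solution. As long as the holes met at $v$ lie in $N_v^B$, the tuple at $v$ stays in $K_v^B$, and the labelings are labelings of $C$. So we meet a new hole, or solve $C$, or reach $g$ with the stated property.

\emph{Step 1: it suffices to find a labeling of $C(S')$ with all its defects in one block.}
Let $X\subseteq B$ be a block. At $v$, each member of $K_v^X$ combines with the rest of $w^X_v$ to give a member of $K_v^B$. Likewise, each near hole of $X$ gives a member of $N_v^B$. So $w^X$ is still faithful at $X$ in $C(S)$, by Lemma~\ref{lem:faithful}.

The section of $S'$ on $X$ at $w^X_v$ is empty. This is clear if $X$ does not meet $v$. Otherwise, a nonempty section would contain a member of $K_v^X$ or of $N_v^X$, because $X$ is a block. A member of $N_v^X$ would be near, as in Lemma~\ref{lem:absorb}. Either way $S'$ would meet $K_v^B\cup N_v^B$.

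Exchanging at $c$ therefore turns $w^X$ into a labeling of $C(S')$ by flipping one edge outside $X$. This labeling has one defect outside $X$, and it is faithful at $X$ by Lemma~\ref{lem:section}. So, given a labeling with all its defects in $X$, Lemma~\ref{lem:absorb} yields a labeling $g$ of $C(S')$ with at most one defect. The relation $T=S\cup S'$ is faithful by the first part of Lemma~\ref{lem:slices}, and $g_v\notin K_v^B$. Hence $(*)$ gives a new hole.

\emph{Step 2: finding a smaller union of blocks.}
Let $\Ff$ be the set of all labelings of $C(S')$ obtained from a member of $\Ww$ by one flip at $v$. Since $S'$ avoids $K_v^B\cup N_v^B$, each member of $\Ww$ gives at least one of these, and each has exactly two defects.

Let $X$ be the block of the conflict. We grow a set $A\subseteq B\setminus X$, each edge of which is the only defect outside $X$ of a known labeling of $C(S')$. Step~1 provides the first edge. The projection $C(S')|A$ is critical. In it, we use Lemma~\ref{lem:connect} to join these known labelings with all members of $\Ff$ that have exactly one defect in $A$. We may obtain a solution of this projection, either from that lemma or from a member of $\Ff$ with no defect in $A$. In that case we apply Lemma~\ref{lem:grow} in the projection that omits $X$. Either $A$ grows or Step~1 applies.

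When this process stops, put $\Sigma=B\setminus A$, so that $X\subseteq\Sigma\subsetneq B$. Every member of $\Ff$ has at most one defect in $\Sigma$. By Lemma~\ref{lem:section}, those with a defect in $\Sigma$ all have the same section on $\Sigma$.

Suppose that a block $Y$ meets both $\Sigma$ and $A$. Take a member of $\Ff$ with a defect in $Y\cap\Sigma$, and move its other defect into $Y\cap A$ along the sequences just found. Then Step~1 applies. So we may assume that $\Sigma$ is a union of blocks.

\emph{Step 3: the smaller candidate.}
Let $w\in\Ww$ have its defect in $\Sigma$. Every flip that turns $w$ into a member of $\Ff$ lies in $A$. By Lemma~\ref{lem:section}, the section of $w$ on $\Sigma$ in $C(S)$ is therefore the common section of Step~2. Hence the labeling $w^\sharp$ that agrees with $w$ on $\Sigma$ and with $f$ on $A$ is a near-solution of $C(S)$.

Apply $(*)$ with $T=S$ to every $w^\sharp$. If we find no new hole, then each $w^\sharp$ is a near-solution of $C$. Moreover, $S$ and $C_v$ agree within distance one of each hole that some $w^\sharp$ has at $v$. For a block $Y\subseteq\Sigma$, the labeling $(w^Y)^\sharp$ is faithful at $Y$ in $C(S)$, so it is also faithful at $Y$ in $C$ by Lemma~\ref{lem:faithful}. The pair $(f,(f')^\sharp)$ is still a conflict. Thus $C[\Sigma;f]$ is a smaller candidate.
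\end{proof}

\section{Characterizing When the Search Stalls}\label{sec:stall}

We now prove Theorem~\ref{thm:soft}. Let $h$ be the given labeling of $J$, and let $s$ be one of its defects. We maintain a set $U$, initially $\{s\}$, that contains no other defect of $h$. For each $e\in U$ we keep a labeling whose defects are those of $h$, with $s$ replaced by $e$. Thus $I=J|U$ is critical.

If we find a solution of $I$, then Lemma~\ref{lem:grow} either improves $h$ or lets us add an edge to $U$. For each $U$, we start with the partition $\Pp$ into single edges, and we apply Lemma~\ref{lem:merge} whenever we find a conflict. There are $O(n^2)$ such events in all. It remains to show that, given $\Pp$, we can efficiently find a solution of $I$ or a conflict, or else conclude that $U$ is soft.

\subsection{Local Instances}

The \emph{active} block of a near-solution $f$ of $I$ is the block $X$ containing its defect. For every $f$ that we meet below, we check that $f|X$ is a labeling of $C^X$, and that every stored near-solution of $X$ can be substituted into $f$. A failure is a conflict.

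We may also assume that $f$ is faithful at $X$. Otherwise, by Lemma~\ref{lem:faithful}, its section at some $v$ contains a tuple $\tau\notin C^X_v$ within distance one of a near hole $\eta$. Substitute into $f$ the solution stored for $\eta$, with $\tau$ at $v$. This gives a solution of $I$ or a conflict with $f^X$.

Call $f$ \emph{tidy} if $f_v|Y\in K_v^Y$ for all blocks $Y$ and all vertices $v$ meeting $Y$, except that each inactive block $Y$ has exactly one vertex $v$ with $f_v|Y\in N_v^Y$ instead. We say that $Y$ is \emph{based} at this vertex.

By Lemma~\ref{lem:connect}, we find a \emph{tour}: a sequence of near-solutions, joined by moves, that contains every $f^X$. We record the part of each of its members on the active block. Every member is then tidy. Indeed, its part on an inactive block $Y$ differs by one flip from that of the nearest member in which $Y$ is active, and this flip produces a hole of that member.

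Let $\Rr\subseteq\Pp$, and let $P$ be a face of $M_v$ that fixes no edge of $\bigcup\Rr$. The \emph{local instance} $L(P,\Rr)$ has a vertex $v$ with relation $P|\bigcup\Rr$. For each $X\in\Rr$ meeting $v$, it also has a vertex with relation $N_v^X$, joined to $v$ by the edges of $X$ at $v$. It is a host of each of these blocks. We put $L_v=L(M_v,\Pp)$. This instance has at most $4^d$ labelings, so we can inspect all of them.

\begin{definition}
A local instance is \emph{regular} if each of its optimal labelings is faithful at every block in which it has a defect.
\end{definition}

A \emph{shadow} of a tidy near-solution $f$ is a labeling of $L_v$ of the following form. It has $f_v$ at $v$. At the vertex of a block $X$, it has $f_v|X$ if $X$ is based at $v$, and a member of $N_v^X$ adjacent to $f_v|X$ otherwise. So it has one defect in each block that meets $v$ and is not based there.

\begin{lemma}\label{lem:simulate}
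Let $\lambda$ be a shadow of a tidy near-solution $f$, and consider a step of the defect of $\lambda$ in the active block $X$. Then we can efficiently find a conflict, or else the step is a move and we find a tidy near-solution having the result as a shadow, with the moved defect in its active block.
\end{lemma}

\begin{proof}
A step at the vertex of $X$ is a move, since $f_v|X\notin N_v^X$. It gives another shadow of $f$. For a step at $v$, substitute into $f$ the stored near-solution given by the part of $\lambda$ on $X$, and take the same step in $I$. If the step is closing, we have solved $I$. Otherwise it moves the defect into a block $Y$.

If $Y$ was based at a vertex other than $v$, its part still contains a member of $N^Y_u$ at that vertex $u$, and we have a conflict. So $Y=X$ or $Y$ was based at $v$, and the step is a move in $L_v$. The new tuple on $Y$ at $v$ is adjacent to a member of $N_v^Y$. Unless we have a conflict, it lies in $C_v^Y$, and hence in $K_v^Y$. If $Y\ne X$, then $X$ is now based at $v$. Thus the new near-solution is as required.
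\end{proof}

\begin{lemma}\label{lem:local}
We can efficiently find a conflict, unless for every $v$ the shadows of the members of the tour are optimal in $L_v$ and $L_v$ is regular.
\end{lemma}

\begin{proof}
We can follow the tour, in either direction, with a shadow $\lambda$. A move of the tour at a vertex other than $v$ leaves $\lambda$ unchanged. For a move at $v$, we first bring the defect of $\lambda$ in the active block to the edge being flipped, by a move at the vertex of that block. We then make the same move at $v$. So $\lambda$ changes only by moves of its defect in the active block, and all shadows of the tour have the same number $k$ of defects.

Suppose that $L_v$ has a labeling $\mu$ with fewer than $k$ defects. By walking $\mu$ towards $\lambda$, we arrange that its defects form a proper subset of those of $\lambda$. Call a defect of $\lambda$ \emph{spare} if it is not a defect of $\mu$, and choose a spare defect $y$. Follow the tour towards a member in which the block of $y$ is active, and stop as soon as the defect of $\lambda$ in the active block is spare.

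Until then, each move of $\lambda$ takes a defect $e$ of $\mu$ to an edge $e'$. We respond by walking the defect $e$ of $\mu$ towards the new $\lambda$, which restores the inclusion. If this walk ends on $e'$, then $y$ is still spare. If it does not, then $e'$ is spare and we stop. So we do stop eventually.

Now walk the spare defect in the active block towards $\mu$. Every defect of $\mu$ is already a defect of $\lambda$, so this walk ends with a step that is not a move. Following the walk with Lemma~\ref{lem:simulate} gives a conflict.

We may therefore assume that the optimum of $L_v$ is $k$. For each block $X$ meeting $v$, a shadow $\lambda^X$ of $f^X$ is optimal and faithful at $X$. By (R3), every edge of $L_v$ is then a defect of an optimal labeling. By Lemma~\ref{lem:absorb}, the least number of defects outside $X$ is $k-1$.

Suppose that an optimal labeling $\mu$ has a defect in $X$ and is not faithful at $X$. Let $A$ be the support outside $X$, and let $\Sigma\supseteq X$ be its complement in $L_v$. By Corollary~\ref{cor:support}, every optimal labeling with a defect in $\Sigma$ has exactly one there, and has the section $L_v[\Sigma;\lambda^X]$. This section is thus critical, and it has no solution. By Lemma~\ref{lem:connect}, a sequence of moves in it leads from $\lambda^X|\Sigma$ to $\mu|\Sigma$.

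Follow these moves with Lemma~\ref{lem:simulate}. We obtain a conflict, or a near-solution of $I$ with active block $X$ whose section on $X$ at $v$ is that of $\mu$. That near-solution is not faithful at $X$, so it also gives a conflict.
\end{proof}

\subsection{From the Count to a Soft Set}

A tidy near-solution gives a base to all blocks but one. The conclusion of Lemma~\ref{lem:local} implies that no vertex can be the base of more blocks than it is now, using stored holes. This is the count mentioned in the introduction. A solution may still exist, because it may use holes that we have not stored. The last lemma shows what the count does imply.

\begin{lemma}\label{lem:stall}
If for every $v$ the shadows of the members of the tour are optimal and $L_v$ is regular, then $U$ is soft in $J$.
\end{lemma}

\begin{proof}
Fix a solution $g$ of $J$ and an edge $z$ in a block $X_0$. A block of a local instance is \emph{open} in a labeling if it contains no defect of that labeling. A \emph{state} consists of:
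\begin{itemize}
\item a family $\Rr\subseteq\Pp$ containing $X_0$;
\item for each $v$, a face $P_v$ of $M_v$ that fixes some edges outside $\bigcup\Rr$ to their values in $g$, such that $L(P_v,\Rr)$ is regular;
\item optimal labelings $\lambda_v$ of these local instances, such that $X_0$ is open in none of them and every other block of $\Rr$ is open in at most one.
\end{itemize}
The shadows of $f^{X_0}$ give a state with $\Rr=\Pp$ and $P_v=M_v$. Choose a state in which $\Rr$ is as small as possible and, subject to this, as many coordinates as possible are fixed. Call a block \emph{rigid at $v$} if it is open in every optimal labeling of $L(P_v,\Rr)$.

\emph{Step 1: no block is rigid, and every block of $\Rr$ other than $X_0$ is open in some $\lambda_v$.}
Otherwise there is a block $Y\ne X_0$ which, at each vertex $v$ meeting it, is rigid or contains a defect of $\lambda_v$. We show that removing $Y$ from $\Rr$ gives a state.

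Fix such a vertex $v$. Put $L=L(P_v,\Rr)$, and let $L'=L(P_v,\Rr\setminus\{Y\})$ be its projection omitting $Y$. The restriction of $\lambda_v$ is optimal in $L'$. If $Y$ is rigid at $v$, this follows from Lemma~\ref{lem:grow}. Otherwise it follows from regularity and Lemma~\ref{lem:absorb}.

To see that $L'$ is regular, let $\mu$ be an optimal labeling of $L'$ with a defect in a block $X$. Let $A$ be the support outside $Y$ in $L$. By Corollary~\ref{cor:support}, the labeling $\nu$ that agrees with $\mu$ on $A$ and with $\lambda_v$ elsewhere is an optimal labeling of $L$. It has a defect in $X$, so it is faithful at $X$. Substituting for its part on $X$ and using (R3) shows that all edges of $X$ at $v$ lie in $A$.

Let $P$ be the face of $P_v$ that fixes $A\setminus X$ as in $\mu_v$. Then $P|X$ avoids $N_v^X$, since otherwise some labeling would have fewer defects in $A$ than $\mu$ has. The sections of $\nu$ and of $\mu$ on $X$ are both slices of $P$. So $\mu$ is faithful at $X$ by Lemma~\ref{lem:slices}. We have found a state with a smaller family, a contradiction.

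\emph{Step 2: each $P_v$ fixes every edge at $v$ outside $\bigcup\Rr$.}
Put $L=L(P_v,\Rr)$ and let $k$ be its optimum. By Step~1, regularity and (R3), every edge of $L$ is a defect of an optimal labeling. So the optimal labelings of $L$ are joined by moves, by Lemma~\ref{lem:connect}.

Suppose that an edge $c\notin\bigcup\Rr$ at $v$ is not fixed. Let $P'$ be the face of $P_v$ that fixes $c$ as in $g$; it is nonempty since it contains $g_v$. Put $L'=L(P',\Rr)$. By Lemma~\ref{lem:section}, all optimal labelings of $L$ are compatible with the same values of $c$. If they are compatible with its value in $g$, then they are exactly the optimal labelings of $L'$. In this case $L'$ is regular by Lemma~\ref{lem:slices}, and replacing $P_v$ by $P'$ gives a state.

Otherwise every labeling of $L'$ has more than $k$ defects. Exchanging at $c$ towards $g_v$ turns $\lambda_v$ into a labeling $\lambda'$ of $L'$ with one additional defect. So $\lambda'$ is optimal, and it has no new open blocks.

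It remains to show that $L'$ is regular. Form $L^+$ from $L$ by keeping the coordinate $c$ at $v$, as an edge to a new vertex that forces its value in $g$. The optimum of $L^+$ is $k+1$. Its optimal labelings are those of $L'$, together with those of $L$ with $c$ as an additional defect. By Lemma~\ref{lem:slices}, those of the second type are faithful at every block in which they have a defect.

Let $\mu$ be of the first type, with a defect in $X$. By Step~1, some $\lambda$ of the second type also has a defect in $X$. By Lemma~\ref{lem:absorb}, the least number of defects outside $X$ is $k$, and both $\lambda$ and $\mu$ attain it. The support $A$ outside $X$ therefore contains $c$. By Corollary~\ref{cor:support}, the labeling that agrees with $\lambda$ on $A$ and with $\mu$ elsewhere is valid and has the same section on $X$ as $\mu$. It is optimal, of the second type, and has a defect in $X$. Hence $\mu$ is faithful at $X$.

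Thus $P'$ and $\lambda'$ give a state. In both cases we have fixed one more coordinate, a contradiction.

\emph{Step 3: assembling the near-solution.}
Each block $Y\in\Rr\setminus\{X_0\}$ is open in exactly one $\lambda_v$, where it carries some $\eta\in N_v^Y$. This hole is near. To see this, move from $\lambda_v$ towards an optimal labeling with a defect in $Y$. When a defect first enters $Y$, the tuple on $Y$ at $v$ is adjacent to $\eta$ and lies in a faithful section.

Label $Y$ by the solution stored for $\eta$. Label $X_0$ by a stored near-solution with defect $z$, and label all edges outside $\bigcup\Rr$ as in $g$. The only defect is $z$, and the labeling agrees with $g$ outside $U$.

We must check that the tuple at each vertex $v$ lies in $M_v$. By (R2), its part on $\bigcup\Rr$ arises from $\lambda_v$ by giving each block $X$ that is not open there a tuple from $K_v^X$. Make these substitutions one block at a time, pairing each tuple with an adjacent member of $N_v^X$. Each substitution is allowed by regularity and gives another optimal labeling. So the resulting tuple lies in $P_v|\bigcup\Rr$. By Step~2, together with the values of $g$ it forms a tuple of $M_v$.
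\end{proof}

Lemmas~\ref{lem:merge}, \ref{lem:local} and~\ref{lem:stall} prove Theorem~\ref{thm:soft}, and with it Theorem~\ref{thm:main}. No procedure is recursive. The loops are nested to constant depth, and each runs $2^{O(d)}n^{O(1)}$ times.

\section{Concluding Thoughts}

We first check that Theorem~\ref{thm:main} goes beyond the coverable $\Delta$-matroids of~\cite{KKR18}. Say that $\beta$ is \emph{reachable} from $\alpha$ in $M$ if it is obtained by repeatedly passing from $\gamma\in M$ to $\gamma\oplus a\oplus b\in M$, where $\gamma\oplus a\notin M$. The relation $M$ is \emph{coverable} if for each $\alpha\in M$ some even $\Delta$-matroid $M_\alpha$ has the following two properties. It contains every tuple reachable from $\alpha$. Moreover, if $\gamma$ is reachable and $\gamma\oplus a\oplus b\in M_\alpha\setminus M$, then both $\gamma\oplus a$ and $\gamma\oplus b$ lie in $M$.

\begin{example}\label{ex:noncover}
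The relation $M=\{(x_1,x_2,x_3,t):x_1+x_2+x_3\text{ is even}\}\cup\{1111\}$ is a $\Delta$-matroid that is not coverable.
\end{example}

\begin{proof}
The first set is a product of $\Delta$-matroids, so only exchanges involving $1111$ need checking. From $1111$, flipping any $x_i$ stays in $M$, and flipping $t$ is completed by an $x_i$ that is $0$ in the target. Towards $1111$, flipping $t$ stays in $M$. Flipping $x_i$ is completed by another $x_j$ if $x=000$, and otherwise by making $t$ equal to $1$.

From $\alpha=0000$ we reach $1100$ and then $1111$. Exchanging in $M_\alpha$ from $0000$ towards $1111$ at $t$ gives a tuple $0000\oplus x_i\oplus t\in M_\alpha\setminus M$. But $0000\oplus x_i\notin M$.
\end{proof}

The factor $2^{O(d)}$ in our running time comes from the stored sets of holes, which need not be bounded by the sizes of the given relations.

\textbf{Question.} Is there a polynomial-time algorithm for $\Delta$-matroids of unbounded arity given as lists of tuples?

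Our refinement is specific to $\Delta$-matroids, whereas the algorithm of~\cite{BGWZ20} can be run on any instance. Zhuk~\cite{Zhu25} has asked for a universal algorithm that also solves perfect matching.

\textbf{Question.} Can the refinement be computed by a linear program, strengthened by parity cuts, that makes no reference to the exchange axiom?

\appendix

\section{From Walks to Connectivity}\label{app:connect}

We prove Lemma~\ref{lem:connect}. Let $f\ne g$ be labelings with $k$ defects, and let $D$ be the set of edge ends at which they differ. We show how to decrease $|D|$ by moves of $f$ and $g$, unless we find a labeling with fewer defects. This suffices, since moves are reversible.

If a defect of one of the two labelings has an end in $D$, we take a step at that end towards the other labeling. Otherwise $f$ and $g$ have the same defects, and $D$ consists of both ends of some edges that are not defects. Choose such an edge $e_0$, and let $h$ be the given labeling with a defect at $e_0$. Consider the walks that bring all defects of $f$ onto those of $h$. Unless they reduce the number of defects, one of their moves flips $e_0$.

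Follow these moves one at a time. Suppose that the next move flips $e$ and $e'$ at $v$, where $e$ is the moving defect. If $f_v\oplus e\oplus c\notin M_v$ for every edge $c$ at $v$ with its ends in $D$, then Lemma~\ref{lem:section} shows that the same move is possible in $g$. We make it in both labelings, which leaves $D$ unchanged.

At the latest when $e'=e_0$, there is an edge $c$ with its ends in $D$ such that $f_v\oplus e\oplus c\in M_v$. We then move the defect of $f$ from $e$ to $c$. This removes one end from $D$ and adds the end of $e$ at $v$. The edge $e$ is still a defect of $g$, so we can take a step of $g$ at this end towards $f$. This step reduces the number of defects or decreases $|D|$ by two. \qed

\end{document}
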